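\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The $4/3$ law for interfaces]{The $4/3$ law for interfaces moving with weakly random spatio-temporal velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider fronts in $\R^n$, $n\ge2$, whose normal velocity is one plus a centered random perturbation of amplitude $\ep$. The perturbation may include advection, and it has finite range of dependence either in time or in space. We prove that the large time speed is $1+\mu\ep^{4/3}+o(\ep^{4/3})$, as predicted by Kerstein and Ashurst in 1992. The coefficient is the growth rate of a Hamilton-Jacobi equation forced by white noise in time, and it depends on the medium only through a covariance. The result determines the limit shape of the reachable sets to first order. We also allow a curvature term. At the critical size $\ep^{2/3}$ it lowers the coefficient and interpolates between the $4/3$ law and a quadratic law.
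\end{abstract}

\maketitle

\section{Introduction}

We determine how much faster a front travels when its velocity has small random fluctuations in space and time. In level-set form, an initially flat front with normal $e$ is the zero set of the solution of
\begin{equation}\label{pde}
\begin{cases}
u_t+\big(1+\ep a(x,t,\omega)-d\,\kappa[u]\big)|Du|+\ep\, b(x,t,\omega)\cdot Du=0 &\text{in }\R^n\times(0,\infty),\\
u(x,0)=x\cdot e,
\end{cases}
\end{equation}
where $\kappa[u]=\operatorname{div}(Du/|Du|)$. The fields $a$ and $b$ are stationary and centered, and $d\ge0$ is the Markstein length. Throughout, $\ep$ is the amplitude of the fluctuations. Their range of dependence is of order one.

When $d=0$, the region behind the front is a reachable set of the control system $|\gamma'-\ep b(\gamma,t)|\le1+\ep a(\gamma,t)$. For media that are periodic in space and stationary ergodic in time, Jing, Souganidis and Tran \cite{JST} showed that the set reachable from a point in time $t$, divided by $t$, converges to a convex body $D_\ep$. Its support function $\ol H_\ep$ is the effective Hamiltonian, and $\ol H_\ep(e)$ is the speed of the flat front. Their theorem does not say what this speed is.

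The same is true of the other existence results in random media. Steady media were treated by Souganidis \cite{S} and by Rezakhanlou and Tarver \cite{RT}. Unsteady incompressible flows were treated by Burago, Ivanov and Novikov \cite{BIN} and by Zhang and Zlato\v s \cite{ZZ}. For motions with curvature we refer to Armstrong and Cardaliaguet \cite{AC} and to Fischer and Ingmanns \cite{FI}. Precise information on the speed has come mostly from shear and cellular flows; see the survey of Xin, Yu and Ronney \cite{XYR}. Cardaliaguet, Le Bris and Souganidis \cite{CLS} obtained expansions for a different kind of perturbation, namely rare defects in a periodic medium.

The size of $\ol H_\ep-1$ for small $\ep$ is an old question in turbulent combustion. Regular perturbation theory suggests the order $\ep^2$, as in the law of Clavin and Williams \cite{CW}. Kerstein and Ashurst \cite{KA} argued that in a random medium the correct order is $\ep^{4/3}$. Mayo and Kerstein \cite{MK1,MK2} supported this by an asymptotic reduction to the Burgers equation with white-in-time forcing, and identified the coefficient with the energy of that equation. The exponent and the form of the answer are due to these authors. To our knowledge, there has been no complete proof, even of the exponent.

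We prove this law in every dimension $n\ge2$, for steady and unsteady media. If $d=\nu\ep^{2/3}$ with $\nu\ge0$ bounded, then the speed of the front is
\begin{equation}\label{law}
1+\mu_\nu(e)\,\ep^{4/3}+o(\ep^{4/3}),
\end{equation}
uniformly in $e$. The coefficient is positive unless a certain covariance is constant. It is nonincreasing in $\nu$, so to leading order curvature slows the front down. This effect is widely expected, see \cite{GLXY}, and was proved for planar shear flows by Lyu, Xin and Yu \cite{LXY}. Finally $\mu_\nu\sim\sigma^2/(4\nu)$ as $\nu\to\infty$, with $\sigma$ explicit. The correction in \eqref{law} then takes the quadratic form $\sigma^2\ep^2/(4d)$. We do not treat $d$ fixed as $\ep\to0$, and we give no rate for the remainder.

The exponent comes from a simple balance. A path that moves sideways by one correlation length in time $N$ loses a distance of order $1/N$ in the direction $e$. By picking the better of two independent stretches of the medium, it gains a distance of order $\ep\sqrt N$. The two are comparable when $N=\ep^{-2/3}$, and the gain per unit time is then $N^{-2}=\ep^{4/3}$. On this time scale the front is approximated by a solution of the equation of Kardar, Parisi and Zhang \cite{KPZ}, with smooth spatial correlations and possibly zero viscosity. For the long time theory of such equations see \cite{EKMS,BCK}; we do not use it.

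The difficulty is that the speed is defined by letting $t\to\infty$ first, whereas the approximation holds for $t=O(N)$, and only in law. Over long times the front meets, and can exploit, arbitrarily atypical parts of the medium. It need not remain a graph, and no gradient bound is available. The noise that it sees depends on its own position. In a steady medium, a part of the front that lags behind enters regions that have already influenced other parts, so successive time intervals are not independent.

We work with the highest and lowest points of the front over each transverse position. They are a subsolution and a supersolution of a single equation for graphs. On a block of time of length $SN$ we prove two estimates. The first is sharp, and fails with probability at most of order $e^{-S^{2/3}}$. The second is crude, but it always holds and has exponential tails uniformly in $\ep$. We then trace the front backward through a chain of blocks and sum over all chains, in the spirit of the estimates for greedy lattice animals \cite{CGGK}. A chain that revisits a part of the medium loses so much height that its weight is negligible. No representation formula for \eqref{pde} is used, and this is why curvature can be included.

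Section \ref{sec:main} contains the assumptions and the statements. The limit equation is studied in Section \ref{sec:limit}, and the estimates on one block are proved in Section \ref{sec:block}. The proofs of the main theorems are completed in Section \ref{sec:proofs}. In Section \ref{sec:appl} we discuss limit shapes, incompressible flows and lattice-stationary media.

\subsection*{Notations}
We set $m=n-1$, identify $e^\perp$ with $\R^m$, and write $Q=[-\frac12,\frac12]^m$ and $\br y=(1+|y|^2)^{1/2}$. For functions of $(y,s)\in\R^m\times[0,\infty)$, the operators $D$ and $\Delta$ act on $y$. The Polish space of $W\in C([0,S];C^3_{\rm loc}(\R^m))$ with $W(\cdot,0)=0$ is denoted by $\X_S$, and
\[
\|W\|_S=\sup_{y\in\R^m,\ s\le S}\br y^{-1/4}\sum_{|\beta|\le3}|D^\beta W(y,s)|.
\]
Constants $C,c>0$ may change from line to line. They never depend on $\ep$ or on the block length $S$.

\section{Assumptions, preliminaries and main results}\label{sec:main}

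\subsection*{The setting and assumptions}
Let $n\ge2$. The random fields $a$ and $b$ are defined on $\R^n\times\R$ and take values in $\R$ and $\R^n$. We refer to the following three conditions together as (A).
\begin{enumerate}
\item[(A1)] The law of $(a,b)$ is invariant under translations of $\R^{n+1}$, and $\E a=0$, $\E b=0$.
\item[(A2)] The fields are Lipschitz in $(x,t)$. They and their $x$-derivatives up to order four are continuous and bounded by a constant $K$.
\item[(A3)] One of the following holds.
\begin{enumerate}
\item[(t)] For every $r$, the restrictions of $(a,b)$ to $\{t\le r\}$ and to $\{t\ge r+1\}$ are independent.
\item[(x)] For every $r$ and every unit vector $e$, its restrictions to $\{x\cdot e\le r\}$ and to $\{x\cdot e\ge r+1\}$ are independent.
\end{enumerate}
\end{enumerate}
Case (t) asks for no mixing in space, and so includes spatially periodic media as in \cite{JST}. Case (x) asks for no mixing in time, and so includes steady media. An example is a sum of small smooth bumps with independent random signs, centered at the points of a Mat\'ern hard-core process of small range.

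Problem \eqref{pde} has a unique viscosity solution, and nondecreasing continuous functions of it are again solutions; see \cite{BSS,Giga}. The upper and lower speeds of the front are
\[
\ol c=\limsup_{t\to\infty}\frac{\sup\{r:u(re,t)\le0\}}t,\qquad
\ul c=\liminf_{t\to\infty}\frac{\inf\{r:u(re,t)\ge0\}}t .
\]
Whenever \eqref{pde} homogenizes locally uniformly, both are equal to $\ol H_\ep(e)$. We will not need to know this.

\subsection*{The limit problem}
Let $f=a+b\cdot e$, and define
\begin{equation}\label{Gamma}
\Gamma(y)=\Gamma_e(y)=\int_\R\E\big[f(y+re,r)f(0,0)\big]\,dr,\qquad y\in e^\perp .
\end{equation}
The integrand vanishes for $|r|>1$. Let $W$ be the centered Gaussian field with covariance
\[
\E W(y,s)W(y',s')=\min(s,s')\,\Gamma(y-y').
\]
Write $\widehat\Gamma$ for the spectral measure of $\Gamma$, and set $\sigma^2=\widehat\Gamma(\R^m\setminus\{0\})$. Thus $\sigma>0$ exactly when $\Gamma$ is not constant, and $\sigma^2=\Gamma(0)$ if $\Gamma$ vanishes at infinity. For $\nu\ge0$, let $U$ solve
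\begin{equation}\label{kpz}
dU=\big(\nu\Delta U+\tfrac12|DU|^2\big)\,ds+dW,\qquad U(\cdot,0)=0,
\end{equation}
in the sense that $U-W$ is a viscosity solution of \eqref{veq} below. We show in Section \ref{sec:limit} that the limit
\begin{equation}\label{mu}
\mu_\nu(e)=\lim_{s\to\infty}\frac{\E U(0,s)}s
\end{equation}
exists and is finite.

\subsection*{Main theorems}

\begin{thm}\label{thm:main}
Assume {\upshape(A)}. For every $\nu_0\ge0$ and $\delta>0$ there is $\ep_0>0$ with the following property. If $0<\ep<\ep_0$, $|e|=1$ and $d=\nu\ep^{2/3}$ with $0\le\nu\le\nu_0$, then almost surely
\[
1+(\mu_\nu(e)-\delta)\ep^{4/3}\le\ul c\le\ol c\le1+(\mu_\nu(e)+\delta)\ep^{4/3}.
\]
\end{thm}

\begin{thm}\label{thm:mu}
Assume {\upshape(A)}. The coefficient $\mu_\nu(e)$ is continuous in $(\nu,e)$ and nonincreasing in $\nu$. It is positive if $\sigma>0$ and zero otherwise. Moreover,
\[
4\nu\mu_\nu(e)\le\sigma^2\qquad\text{and}\qquad\lim_{\nu\to\infty}4\nu\mu_\nu(e)=\sigma^2 .
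\]
\end{thm}

The proof also describes the front itself. Set $N=\ep^{-2/3}$, so that $\nu=dN$, and let
\begin{equation}\label{heights}
\begin{aligned}
h^+(y,s)&=\sup\{Z:\ u(y+(Ns+Z/N)e,\,Ns)\le0\},\\
h^-(y,s)&=\inf\{Z:\ u(y+(Ns+Z/N)e,\,Ns)\ge0\}.
\end{aligned}
\end{equation}

\begin{thm}\label{thm:front}
Assume {\upshape(A)}, and fix $e$ and $\nu$. As $\ep\to0$, both $h^+$ and $h^-$ converge in law to $U$. More precisely, every sequence $\ep\to0$ has a subsequence along which the media can be coupled so that, almost surely, $h^\pm\to U$ locally uniformly in $\R^m\times[0,\infty)$.
\end{thm}

\section{The noise and the limit equation}\label{sec:limit}

From now on $\nu\le\nu_0$, and $S\ge2$ is an integer. When directions $e_i$ converge to $e$, we identify the spaces $e_i^\perp$ with $\R^m$ by convergent isometries.

\subsection*{The noise seen by a flat front}
For $N\ge1$ define
\[
W_N(y,s)=\sqrt N\int_0^sf(y+Nre,Nr)\,dr,\qquad
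\Theta_k(y)=\sup_{k\le s\le k+1}\sum_{|\beta|\le3}\big|D^\beta\big(W_N(y,s)-W_N(y,k)\big)\big|.
\]
The size of the noise on $[0,S]$ is measured by
\begin{equation}\label{A}
M_k=\sup_y\big(\Theta_k(y)^2-\br y/S\big)_+,\qquad A=\sum_{k=0}^{S-1}(1+M_k).
\end{equation}

\begin{lem}\label{lem:noise}
Uniformly in $N$ and $e$,
\begin{equation}\label{Atail}
\bP(A\ge x)\le e^{-cx}\qquad\text{for }x\ge CS\log S.
\end{equation}
If $N_i\to\infty$ and $e_i\to e$, then $W_{N_i}$ converges in law in $\X_S$ to $W$. Moreover, $\|W\|_S<\infty$ almost surely and $\bP(\|W\|_S>S)\le Ce^{-cS}$.
\end{lem}

\begin{proof}
Let $F(r)$ be a centered process with range of dependence one and $|F|\le L$. Cut $[Ns,Ns']$ into intervals of length at most one and separate the even ones from the odd ones. Hoeffding's lemma and the Cauchy-Schwarz inequality give
\[
\E\exp\Big(\theta N^{-1/2}\int_{Ns}^{Ns'}F\,dr\Big)\le\exp\big(C\theta^2L^2|s-s'|\big),\qquad\theta\in\R.
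\]
In either case of (A3), this applies to $D^\beta f(y+re,r)$ with $|\beta|\le3$, and to the difference of two such processes. Hence, on unit time intervals, $D^\beta(W_N(y,s)-W_N(y,k))$ has subgaussian increments for the metric $C(|y-y'|+|s-s'|^{1/2})$. This gives tightness in $\X_S$. By chaining \cite{BLM}, it also gives $\lambda_0>0$ such that
\begin{equation}\label{chain}
\E\sup_{y\in j+Q}e^{\lambda_0\Theta_k(y)^2}\le2\qquad\text{for all }j\in\Z^m\text{ and }k.
\end{equation}
Summing over $j$, we find $\E e^{\lambda_0M_k}\le C\sum_je^{-\lambda_0|j|/S}\le CS^m$. The $M_k$ with indices of the same parity are independent. Therefore $\E e^{\lambda_0A/2}\le(CS^m)^S$, and \eqref{Atail} follows.

The covariance of $W_{N_i}$ converges to that of $W$. The central limit theorem for bounded $1$-dependent arrays identifies the finite dimensional limits. The bound \eqref{chain} passes to $W$, so $\|W\|_S<\infty$ by the Borel-Cantelli lemma. Finally, $\|W\|_S$ has the law of $\sqrt S\|W\|_1$, and $\|W\|_1$ has Gaussian tails.
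\end{proof}

\subsection*{The control formula}
For the moment let $W\in\X_S$ be deterministic, with $\|W\|_S<\infty$. Let $B$ be an auxiliary Brownian motion in $\R^m$, with expectation $\bE$. A control is a progressively measurable process $\alpha$ with $\bE\int|\alpha|^2<\infty$. Its path from $y$ is
\[
X_r=y+\int_0^r\alpha+\sqrt{2\nu}B_r .
\]
For continuous $g$ of at most linear growth, set
\begin{equation}\label{control}
\begin{aligned}
U[g](y,s)&=\sup_\alpha\Big\{I(\alpha)+\bE\Big[g(X_s)-\frac12\int_0^s|\alpha_r|^2\,dr\Big]\Big\},\\
I(\alpha)&=W(y,s)+\bE\int_0^s(\alpha_r\cdot DW+\nu\Delta W)(X_r,s-r)\,dr .
\end{aligned}
\end{equation}
If $W$ is piecewise $C^1$ in time, It\^o's formula gives
\begin{equation}\label{ito}
I(\alpha)=\bE\int_0^s\partial_sW(X_r,s-r)\,dr .
\end{equation}
The map $g\mapsto U[g]$ is monotone and convex, and it commutes with the addition of constants. By dynamic programming \cite{FS}, $U[g](\cdot,s+s')$ is obtained by applying \eqref{control} for time $s'$ to the datum $U[g](\cdot,s)$ and the noise $W(\cdot,s+\cdot)-W(\cdot,s)$. The function $U$ in \eqref{kpz} is $U[0]$.

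\begin{lem}\label{lem:control}
Let $g$ be $2$-Lipschitz. Then
\begin{equation}\label{lip}
|U[g]-g|+|DU[g]|\le C(S+\|W\|_S)^C\br y^{1/2}\qquad\text{in }\R^m\times[0,S].
\end{equation}
The function $v=U[g]-W$ is a continuous viscosity solution of
\begin{equation}\label{veq}
v_s=\nu\Delta(v+W)+\tfrac12|D(v+W)|^2,\qquad v(\cdot,0)=g .
\end{equation}
It lies above every upper semicontinuous subsolution bounded above by a multiple of $\br y$. It lies below every lower semicontinuous supersolution bounded below by a multiple of $-\br y$.
\end{lem}

\begin{proof}
Let $P$ denote any quantity bounded by $C(S+\|W\|_S)^C$, and let $\mathcal E=\bE\int_0^s|\alpha|^2$. We have $\bE\sup_r\br{X_r}^2\le C(\br y^2+S\mathcal E+S)$. By H\"older's inequality,
\begin{equation}\label{holder}
\bE|X_s-y|+\bE\int_0^s\br{X_r}^{1/4}(1+|\alpha_r|)\,dr\le P\big(\br y^{1/4}+\mathcal E^{1/8}\big)(1+\mathcal E)^{1/2}.
\end{equation}
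If $\alpha$ does at least as well as the zero control, then $\mathcal E$ is bounded by an expression of the form on the right. Hence $\mathcal E\le P\br y^{1/2}$, and for such controls \eqref{holder} is at most $P\br y^{1/2}$. This bounds $U[g]-g$. Using the same control from a nearby starting point translates the whole path, and the same estimate then bounds $DU[g]$.

Dynamic programming shows that $v$ is a continuous viscosity solution. One may first impose $|\alpha|\le R$ and then let $R\to\infty$, since \eqref{lip} is uniform in $R$.

For the comparison, double the variables as in \cite{CIL}, with the penalization $\pi=\theta e^{Ls}\br y^2$ and $\theta e^{LS}\le1$. Because $v$ is one of the two functions, the gradient $p$ at the maximum point satisfies $|p|\le P\br y^{1/2}$. If the comparison fails, then for small $\theta$ we obtain, after removing the doubling,
\[
L\pi\le(|p|+|DW|)|D\pi|+\tfrac12|D\pi|^2+\nu\Delta\pi\le P\pi
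\]
at some point. This is impossible for $L>P$.
\end{proof}

\subsection*{The growth rate}
Now let $W$ be the Gaussian field. For fixed $s$, the variables $I(\alpha)$ form a centered Gaussian family with
\begin{equation}\label{cov}
\E I(\alpha)I(\alpha')=\int_0^s\bE\,\Gamma(X_r-X'_r)\,dr,
\end{equation}
where $X'$ is the path of $\alpha'$ driven by an independent copy of $B$. To see this, interpolate $W$ linearly in time, compute the covariance from \eqref{ito}, and send the mesh to zero. The supremum in \eqref{control} can be restricted to a countable dense set of controls. Gaussian concentration \cite{BLM} therefore gives
\begin{equation}\label{conc}
\bP\big(|U[g](y,s)-\E U[g](y,s)|\ge x\big)\le2e^{-cx^2/s}.
\end{equation}
The same holds for $\sup_QU[g](\cdot,s)$.

\begin{prop}\label{prop:limit}
The limit $\mu=\mu_\nu(e)$ in \eqref{mu} exists, is finite, and equals $\sup_{s>0}\E U(0,s)/s\ge0$. For every $\delta>0$ there is $\eta\in(0,1]$ such that, for all large $S$,
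\begin{equation}\label{good}
\bP\Big(\max_\pm\sup_Q\big|U[\pm\eta\br\cdot](\cdot,S)-\mu S\big|\ge\delta S\Big)\le e^{-S^{2/3}}.
\end{equation}
\end{prop}

\begin{proof}
We first prove a linear bound. Let $\ell_k(j)=\sup_{j+Q}U[\br\cdot](\cdot,k)$. For every $j\in\Z^m$,
\[
U[\br\cdot](y,k)\le C+\sup_{j'}\big(\ell_k(j')-2|j-j'|\big)+2\br{y-j}.
\]
Dynamic programming gives
\[
\ell_{k+1}(j)\le C+\sup_{j'}\big(\ell_k(j')-2|j-j'|\big)+\chi_{k,j},
\]
where $\chi_{k,j}$ is independent of $\ell_k$ and has the law of $\sup_QU[2\br\cdot](\cdot,1)$. Since $\E e^{\chi_{k,j}}<\infty$, induction yields $\E e^{\ell_k(j)}\le C^{k+1}e^{|j|}$. Thus
\begin{equation}\label{linear}
\E U[\br\cdot](0,S)\le C_1S .
\end{equation}

The zero control shows that $\E U(0,s)\ge0$, and $\E U(y,s)$ does not depend on $y$. By dynamic programming, independence of the increments of $W$, and Jensen's inequality,
\[
\E U(0,s+s')\ge\E U(0,s)+\E U(0,s').
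\]
The first claim follows from Fekete's lemma and \eqref{linear}.

Monotonicity and convexity in the datum give
\[
0\le U[0]-U[-\eta\br\cdot]\le U[\eta\br\cdot]-U[0]\le\eta\big(U[\br\cdot]-U[0]\big).
\]
Choose $\eta$ with $C_1\eta\le\delta/4$. By \eqref{linear} and stationarity,
\[
|\E U[\pm\eta\br\cdot](y,S)-\mu S|\le\delta S/2\qquad\text{for all }y\in Q
\]
when $S$ is large. On the event $\{\|W\|_S\le S\}$, the two functions are $S^C$-Lipschitz in $Q$ by \eqref{lip}. Now \eqref{good} follows by applying \eqref{conc} on a grid of polynomially many points, and using Lemma \ref{lem:noise} for the complementary event.
\end{proof}

\section{The front over one block of time}\label{sec:block}

\subsection*{The equation for the heights}
Given $p\in\R^m$, write $q=(1+|p|^2/N^2)^{1/2}$. For a symmetric matrix $\Xi$ define
\[
G_N(\Xi,p,Z,y,s)=N^2(q-1)+\sqrt N\Big(aq+b\cdot e-\frac{b\cdot p}N\Big)+\nu\tr\Big[\Big(\mathrm{Id}-\frac{p\otimes p}{N^2q^2}\Big)\Xi\Big],
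\]
where $a$ and $b$ are evaluated at $(y+(Ns+Z/N)e,Ns)$.

\begin{lem}\label{lem:graph}
We have $-2K\sqrt Ns\le h^-\le h^+\le2K\sqrt Ns$. The function $h^+$ is an upper semicontinuous subsolution, and $h^-$ is a lower semicontinuous supersolution, of
\begin{equation}\label{graph}
h_s=G_N(D^2h,Dh,h,y,s).
\end{equation}
\end{lem}

\begin{proof}
Comparison with planes gives $|u-x\cdot e+t|\le2K\ep t$. Since $\ep N^2=\sqrt N$ and $u$ is continuous, the bounds and the semicontinuity follow.

The function $\mathbf 1_{\{u>0\}}$ is the increasing limit of $\min(1,ku_+)$, so it is a supersolution of the equation in \eqref{pde}. Suppose that $\varphi$ touches $h^+$ from above. Then
\[
\Psi(x,t)=x\cdot e-t-N^{-1}\varphi(y,t/N),\qquad y=x-(x\cdot e)e,
\]
locally touches $\mathbf 1_{\{u>0\}}$ from below at the corresponding point of the front. We have $D\Psi=e-D\varphi/N\ne0$, $\Psi_t=-1-\varphi_s/N^2$ and $D^2\Psi=-D^2\varphi/N$. The viscosity inequality for $\Psi$, multiplied by $N^2$, is $\varphi_s\le G_N$. For $h^-$, argue in the same way with the subsolution $-\mathbf 1_{\{u<0\}}$.
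\end{proof}

We use three properties of $G_N$. Since $0\le q-1\le\min(|p|/N,|p|^2/2N^2)$, assumption (A2) gives
\begin{align}
|G_N|&\le\tfrac12|p|^2+m\nu_0\|\Xi\|+2K\sqrt N+2KN^{-1/2}|p|,\label{G1}\\
|G_N-\partial_sW_N(y,s)|&\le\tfrac12|p|^2+m\nu_0\|\Xi\|+2KN^{-1/2}(|p|+|Z|).\label{G2}
\end{align}
Also, as $N\to\infty$,
\begin{equation}\label{G3}
G_N-\partial_sW_N(y,s)-\tfrac12|p|^2-\nu\tr\Xi\to0,
\end{equation}
uniformly for bounded $(\Xi,p,Z)$, and uniformly over $(y,s)$ and over all media satisfying (A2).

In the rest of this section, sub- and supersolutions of \eqref{graph} are bounded and semicontinuous on $\R^m\times[0,S]$. As usual for parabolic equations, the viscosity inequalities also hold at extrema relative to earlier times.

\subsection*{A priori bounds and stability}

\begin{lem}\label{lem:apriori}
Let $\sqrt N\ge24KS$. If $h$ is a subsolution of \eqref{graph} with $h(\cdot,0)\le\br\cdot$, then
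\begin{equation}\label{apriori}
h\le\br y+C\sqrt Ns\qquad\text{and}\qquad h\le C(A+\br y)\qquad\text{in }\R^m\times[0,S].
\end{equation}
If $h$ is a supersolution with $h(\cdot,0)\ge-\br\cdot$, then $-h$ satisfies the same bounds.
\end{lem}

\begin{proof}
By \eqref{G1}, the function $\br y+C\sqrt Ns$ and all its vertical translates are strict supersolutions. They tend to infinity with $|y|$, so sliding them down gives the first bound.

For the second bound, write $s=k+\tau$ with $0\le\tau\le1$, and use on $[k,k+1]$ the barrier
\[
\varphi_k=W_N(y,s)-W_N(y,k)+\Big(1+\frac{5k+4\tau}S\Big)\br y+L\int_0^s\Big(1+M_{\lfloor r\rfloor}+\frac AS\Big)dr+\sum_{l<k}(1+M_l).
\]
The constant $L\ge3$ is chosen below. We have $\varphi_0(\cdot,0)=\br\cdot$. Since $\Theta_k\le1+\Theta_k^2\le1+M_k+\br y/S$, we also have $\varphi_k\le\varphi_{k+1}$ at time $k+1$. Moreover,
\[
|D\varphi_k|,\ \|D^2\varphi_k\|\le\Theta_k+6,\qquad|\varphi_k|\le\Theta_k+6\br y+(2L+1)A .
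\]
Because $2KN^{-1/2}\le1/(12S)$, the right side of \eqref{G2}, evaluated on $\varphi_k$, is at most
\[
3\Theta_k^2+C+\frac{\br y}S+\frac{LA}S\le3M_k+C+\frac{4\br y}S+\frac{LA}S,
\]
with $C$ independent of $L$. For $L\ge C$ this is at most $\partial_s\varphi_k-\partial_sW_N$. Adding $\theta e^s$ to $\varphi_k$, with $\theta>0$, raises the time derivative by $\theta e^s$ and raises the right side of \eqref{G2} by less. Thus $\varphi_k+\theta e^s$ is a strict supersolution for every $\theta>0$.

Suppose that $h\le\varphi_k$ at time $k$, but not on all of $[k,k+1]$. For the least $\theta>0$ such that $h\le\varphi_k+\theta e^s$ on this interval, the two functions touch at a time $s>k$. This is a contradiction. By induction $h\le\varphi_k\le C(A+\br y)$ for all $k$.

The bounds \eqref{G1} and \eqref{G2} are two-sided, so the same argument applies to $-h$ and $-W_N$ when $h$ is a supersolution.
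\end{proof}

\begin{lem}\label{lem:stable}
Let $N_i\to\infty$ and $\nu_i\to\nu$, and consider deterministic media satisfying {\upshape(A2)}. Suppose that the corresponding quantities $A_i$ are bounded and that $W_{N_i}\to W$ in $\X_S$, where $\|W\|_S<\infty$. Let $g=\eta\br\cdot$ with $|\eta|\le1$. If $h_i$ are subsolutions with $h_i(\cdot,0)\le g$, then
\[
\limsup_{i\to\infty}\ \sup_{\mathcal C}\,(h_i-U[g])\le0\qquad\text{for every compact }\mathcal C\subset\R^m\times[0,S].
\]
The symmetric statement holds for supersolutions with $h_i(\cdot,0)\ge g$.
\end{lem}

\begin{proof}
Let $\ol v$ be the upper half-relaxed limit of $h_i-W_{N_i}$. By Lemma \ref{lem:apriori} and the bound $|W_{N_i}|\le A_i+\br y$, it is at most a multiple of $\br y$.

Suppose that $\ol v-\varphi$ has a strict local maximum at a positive time. Along a subsequence, $h_i-W_{N_i}-\varphi$ has local maxima at points converging to it, and the values of $h_i$ there are bounded. Use $W_{N_i}+\varphi$ as a test function in \eqref{graph}. The term $\partial_sW_{N_i}$ cancels, and \eqref{G3} shows that $\ol v$ is a subsolution of the equation in \eqref{veq}.

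Suppose next that $\ol v(y_0,0)>g(y_0)$. Apply the same argument to $\varphi=|y-y_0|^2/\theta+Ls$, with $\theta$ small and then $L$ large. At the maximum point we have $\ol v>g$, so the approximating maxima occur at positive times. The viscosity inequality then bounds $L$ in terms of $\theta$, which is a contradiction. Thus $\ol v(\cdot,0)\le g$, and Lemma \ref{lem:control} gives $\ol v\le U[g]-W$. The proof for supersolutions is the same.
\end{proof}

\subsection*{The estimate on a block}
Fix a sequence $(\ep_i,e_i,\nu_i)\to(0,e,\nu)$ and write $\mu=\mu_\nu(e)$. Equation \eqref{graph} now refers to the $i$th member of the sequence.

\begin{prop}\label{prop:block}
Let $\delta>0$, and let $\eta$ be as in Proposition \ref{prop:limit}. For every sufficiently large $S$, and then for every sufficiently large $i$, there is a random variable $Y$, which is a Borel function of $W_{N_i}\in\X_S$, with the following properties.
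\begin{enumerate}
\item[(i)] Every subsolution with $h(\cdot,0)\le\eta\br\cdot$ satisfies $h(\cdot,S)\le\mu S+Y$ in $Q$.
\item[(ii)] Every supersolution with $h(\cdot,0)\ge-\eta\br\cdot$ satisfies $h(\cdot,S)\ge\mu S-Y$ in $Q$.
\item[(iii)] With $\lambda=S^{-1/2}$, we have $\bP(Y\ge x)\le e^{-4\lambda(x-\delta S)}$ for all $x\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
By inner regularity, there is a compact set $\mathcal K\subset\X_S$ with $\bP(W\in\mathcal K)\ge1-2e^{-S^{2/3}}$ on which $\|W\|_S$ is finite and the event in \eqref{good} does not occur.

We claim that $\mathcal K$ has an open neighborhood $\mathcal O$ such that, for large $i$, (i) and (ii) hold with $Y=\delta S$ for every medium with $W_{N_i}\in\mathcal O$ and $A\le S^2$. Otherwise there would be a sequence of counterexamples with $i\to\infty$ and $\dist(W_{N_i},\mathcal K)\to0$. A subsequence of the $W_{N_i}$ would converge to an element of $\mathcal K$, contradicting Lemma \ref{lem:stable}.

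Let $\mathcal G=\{W_{N_i}\in\mathcal O,\ A\le S^2\}$. By Lemma \ref{lem:noise} and the portmanteau theorem, $\bP(\mathcal G^c)\le4e^{-S^{2/3}}$ for large $i$. Set $Y=\delta S$ on $\mathcal G$ and $Y=C_2A$ on $\mathcal G^c$. Since $A\ge S$, Lemma \ref{lem:apriori} gives (i) and (ii) on $\mathcal G^c$ for a suitable constant $C_2$.

Property (iii) is trivial for $x\le\delta S$. For $\delta S<x\le CS\log S$, we have
\[
\bP(Y\ge x)\le4e^{-S^{2/3}}\le e^{-4\lambda x}
\]
when $S$ is large. For $x>CS\log S$, \eqref{Atail} gives $\bP(Y\ge x)\le e^{-cx}\le e^{-4\lambda x}$.
\end{proof}

\section{The proofs of the main results}\label{sec:proofs}

\subsection*{The large time speed}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a sequence $(\ep_i,e_i,\nu_i)\to(0,e,\nu)$ and $\delta>0$. We choose $\eta$ as in Proposition \ref{prop:block}, then $S$ large, and then $i$ large. We omit the index $i$, but keep $\mu$ for the coefficient of the limit $(e,\nu)$. We will show that, almost surely,
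\begin{equation}\label{goal}
\mu-3\delta\le\liminf_{s\to\infty}\frac{h^-(0,s)}s\le\limsup_{s\to\infty}\frac{h^+(0,s)}s\le\mu+3\delta .
\end{equation}

\emph{Step 1: Chains of blocks.}
For $j\in\Z^m$, $\zeta\in\Z$ and an integer $k\ge0$, the function $h^+(j+y,kS+s)-\zeta$ is a subsolution of \eqref{graph} for the medium translated by
\[
\big(j+(NkS+\zeta/N)e,\ NkS\big).
\]
Let $Y(j,\zeta,k)$ be the variable of Proposition \ref{prop:block} for this translate. It depends only on the medium in the region
\begin{equation}\label{slab}
NkS\le t\le N(k+1)S,\qquad NkS\le x\cdot e-\zeta/N\le N(k+1)S .
\end{equation}
Define the integers
\[
\psi(j)=\lfloor\eta\dist(0,j+Q)\rfloor,\qquad
\ell_k(j)=\Big\lceil\sup_{j+Q}h^+(\cdot,kS)\Big\rceil,\qquad
\zeta_k(j)=\max_{j'}\big(\ell_k(j')-\psi(j-j')\big).
\]
The maximum is attained because $\ell_k$ is bounded. By construction,
\[
h^+(y,kS)\le\zeta_k(j)+\eta\br{y-j}\qquad\text{for all }y.
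\]
Let $R=C\sqrt NS$, with $C$ large. Proposition \ref{prop:block} and the first bound in \eqref{apriori} give
\begin{equation}\label{step}
\ell_{k+1}(j)\le\zeta_k(j)+\min\big(\mu S+Y(j,\zeta_k(j),k)+1,\ R\big).
\end{equation}
The first bound in \eqref{apriori} also gives
\begin{equation}\label{between}
h^+(0,s)\le\zeta_k(0)+R\qquad\text{for }kS\le s\le(k+1)S .
\end{equation}

Fix $J\ge1$ and set $j_J=0$. Going backward, let $j_k$ be a maximizer in the definition of $\zeta_{k+1}(j_{k+1})$. Write
\[
\zeta_k=\zeta_k(j_k),\qquad\xi_k=j_{k+1}-j_k,\qquad z_k=\zeta_{k+1}-\zeta_k .
\]
Then $\zeta_0=0$, and by \eqref{step}, for $0\le k<J$,
\begin{align}
z_k+\psi(\xi_k)&\le R,\label{c1}\\
z_k+\psi(\xi_k)&\le\mu S+Y(j_k,\zeta_k,k)+1.\label{c2}
\end{align}

We call any sequence $(\xi_k,z_k)_{k<J}$ in $\Z^m\times\Z$ satisfying \eqref{c1} a chain. Together with $j_J=0$ and $\zeta_0=0$, it determines all the $j_k$ and $\zeta_k$. We have shown that $e^{\lambda\zeta_J(0)}\le\Sigma_J$, where $\Sigma_J$ is the sum of $\prod_ke^{\lambda z_k}$ over the chains that satisfy \eqref{c2} for all $k$.

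\emph{Step 2: Independence along a chain.}
Fix a deterministic chain. Call $k<J$ a record if
\[
\zeta_k+Nk\ge\zeta_l+Nl\qquad\text{for all }l<k.
\]
In particular, $0$ is a record. If $k$ is a record and $l\le k-2$, then
\[
(NkS+\zeta_k/N)-(NlS+\zeta_l/N)\ge(NS-1)(k-l)\ge NS+1 .
\]
Hence the regions \eqref{slab} for $k$ and $l$ are separated by at least one, both in $t$ and in $x\cdot e$. In either case of (A3), the variables $Y(j_k,\zeta_k,k)$ at records of the same parity are therefore independent.

Call step $k$ regular if $k$ is a record, and either $k+1$ is a record or $k+1=J$. The probability that \eqref{c2} holds at all regular steps is at most the geometric mean of the probabilities for the even ones and for the odd ones. By Proposition \ref{prop:block}(iii), it is at most
\begin{equation}\label{prob}
\prod_{k\text{ regular}}e^{-2\lambda(z_k+\psi(\xi_k)-\theta)_+},\qquad\text{where }\theta=(\mu+\delta)S+1 .
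\end{equation}

The other steps form groups $k,\dots,k'-1$ with $k'\ge k+2$. Here $k$ is a record, and $k'$ is the next record, or $k'=J$ if there is none. Since $k'-1$ is not a record and $k$ is the last record before it,
\[
\zeta_{k'-1}-\zeta_k<-N(k'-1-k).
\]
For large $i$ we have $R\le N/2$, and so \eqref{c1} gives
\[
\zeta_{k'}-\zeta_k\le R-N(k'-1-k)\le-\tfrac N4(k'-k).
\]
Consequently, over each group,
\begin{equation}\label{group}
\prod_{l=k}^{k'-1}e^{\lambda z_l}\le\prod_{l=k}^{k'-1}e^{\lambda z_l/2-\lambda N/8}.
\end{equation}

\emph{Step 3: The upper bound.}
By \eqref{prob} and \eqref{group}, each step of a chain contributes one of two explicit factors. Summing over all chains, we obtain $\E\Sigma_J\le(T_1+T_2)^J$, where
\begin{align*}
T_1&=\sum_{\xi,z}e^{\lambda z-2\lambda(z+\psi(\xi)-\theta)_+}
=\sum_\xi e^{\lambda(\theta-\psi(\xi))}\sum_ze^{-\lambda|z+\psi(\xi)-\theta|}
\le C\eta^{-m}\lambda^{-m-1}e^{\lambda\theta},\\
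T_2&=\sum_\xi\ \sum_{z\le R-\psi(\xi)}e^{\lambda z/2-\lambda N/8}
\le C\eta^{-m}\lambda^{-m-1}e^{\lambda(R/2-N/8)}.
\end{align*}
Since $\lambda\delta S=\delta\sqrt S$, we can choose $S$ so large that $T_1+1\le e^{\lambda(\mu+2\delta)S}$. Since $R=o(N)$, we then have $T_2\le1$ for large $i$. Therefore
\[
\bP\big(\zeta_J(0)\ge(\mu+3\delta)SJ\big)\le e^{-\lambda\delta SJ}.
\]
The Borel-Cantelli lemma and \eqref{between} give the last inequality in \eqref{goal}.

\emph{Step 4: The lower bound.}
Repeat Step 1 with
\[
\ell_k(j)=\Big\lfloor\inf_{j+Q}h^-(\cdot,kS)\Big\rfloor,\qquad
\zeta_k(j)=\min_{j'}\big(\ell_k(j')+\psi(j-j')\big).
\]
We obtain $h^-(0,s)\ge\zeta_k(0)-R$ on $[kS,(k+1)S]$. The conditions on the chain become
\[
z_k-\psi(\xi_k)\ge-R,\qquad z_k-\psi(\xi_k)\ge\mu S-Y(j_k,\zeta_k,k)-1 .
\]
Now $z_k\ge-N$, so every index is a record. With $\theta'=(\mu-\delta)S-1$, the same summation gives
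\[
\E e^{-\lambda\zeta_J(0)}\le\Big(\sum_{\xi,z}e^{-\lambda z-2\lambda(\theta'+\psi(\xi)-z)_+}\Big)^J
\le\big(C\eta^{-m}\lambda^{-m-1}e^{-\lambda\theta'}\big)^J\le e^{-\lambda(\mu-2\delta)SJ}.
\]
The Borel-Cantelli lemma completes the proof of \eqref{goal}.

\emph{Step 5: Uniformity.}
By \eqref{heights},
\[
\ol c=1+N^{-2}\limsup_{s\to\infty}\frac{h^+(0,s)}s,\qquad
\ul c=1+N^{-2}\liminf_{s\to\infty}\frac{h^-(0,s)}s,
\]
and $N^{-2}=\ep^{4/3}$. So, along every sequence $(\ep_i,e_i,\nu_i)\to(0,e,\nu)$, the variables $\ep_i^{-4/3}(\ol c-1)$ and $\ep_i^{-4/3}(\ul c-1)$ converge to $\mu_\nu(e)$ in $L^\infty(\bP)$.

Given $(e_i,\nu_i)\to(e,\nu)$, first apply this with $(e_i,\nu_i)$ held fixed. It yields $\ep_i<1/i$ for which both variables are within $1/i$ of $\mu_{\nu_i}(e_i)$. It follows that $\mu_{\nu_i}(e_i)\to\mu_\nu(e)$, so the coefficient is continuous. The uniform statement now follows from the compactness of $\{|e|=1\}\times[0,\nu_0]$.
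\end{proof}

\subsection*{The coefficient and the profile of the front}

\begin{proof}[Proof of Theorem \ref{thm:mu}]
Continuity was shown in Step 5 above.

For the monotonicity, let $\nu'>\nu$ and write the Brownian term of the $\nu'$ problem as $\sqrt{2\nu}B+\sqrt{2(\nu'-\nu)}B'$, with $B'$ independent of $B$. Take finitely many controls for this problem, and interpolate $W$ in time so that \eqref{ito} applies. In the payoffs, average first over $B$ and last over $B'$. Moving the maximum over the controls inside the last average can only increase it.

For fixed $B'$, each control is admissible for the $\nu$ problem, and all the paths are translated by the same function $\sqrt{2(\nu'-\nu)}B'_r$. As the mesh tends to zero, this common translation cancels in the covariance \eqref{cov}. Hence, in the limit, the expected maximum is at most the value of $\E U(0,s)$ for $\nu$. Exhausting a countable dense set of controls, we conclude that $\mu_{\nu'}\le\mu_\nu$.

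An atom of $\widehat\Gamma$ at the origin adds to $W$ a Brownian motion that does not depend on $y$. This does not change $\E U$. So we may assume that $\Gamma(0)=\sigma^2$. In particular, $\mu_\nu=0$ if $\sigma=0$.

For $\nu>0$, \eqref{control} is the variational form \cite{BD} of the Cole-Hopf formula
\[
U(0,s)=2\nu\log\bE\,e^{\mathcal I/(2\nu)},\qquad\mathcal I=\int_0^sW(\sqrt{2\nu}B_{s-r},dr);
\]
see also \cite{BC}. Given $B$, the variable $\mathcal I$ is centered Gaussian with variance $\sigma^2s$. Jensen's inequality gives $\E U(0,s)\le\sigma^2s/(4\nu)$.

For the lower bound, take $s=\tau/\nu$. By Brownian scaling, $\mathcal I$ may be replaced by $\nu^{-1/2}\mathcal I_1$, where $\mathcal I_1$ corresponds to $\nu=1$ and $s=\tau$. Let $\theta=\frac12\nu^{-3/2}$. Since $\mu_\nu\ge\E U(0,s)/s$ and $\E\bE\mathcal I_1=0$,
\[
\nu\mu_\nu\ge\frac1{2\tau}\,\E\Big[\theta^{-2}\big(\log\bE e^{\theta\mathcal I_1}-\theta\bE\mathcal I_1\big)\Big].
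\]
The expression in square brackets is nonnegative. As $\theta\to0$, it converges to half the variance of $\mathcal I_1$ under $\bE$. By Fatou's lemma and \eqref{cov},
\[
\liminf_{\nu\to\infty}4\nu\mu_\nu\ge\frac1\tau\int_0^\tau\!\!\int_{\R^m}\big(1-e^{-2|k|^2r}\big)\,\widehat\Gamma(dk)\,dr .
\]
The right side tends to $\sigma^2$ as $\tau\to\infty$. If $\sigma>0$, it follows that $\mu_\nu>0$ for large $\nu$, and hence for all $\nu\ge0$ by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:front}]
By Lemma \ref{lem:noise}, the pairs $(W_N,A)$ are tight for every $S$. Pass to a subsequence along which they converge in law, jointly for all $S$. By Skorokhod's theorem, the media can be coupled so that this convergence is almost sure. Apply Lemma \ref{lem:stable} with $g=0$ to $h^+$ and to $h^-$, and recall that $h^-\le h^+$.
\end{proof}

\section{Further applications}\label{sec:appl}

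\subsection*{The limit shape of the reachable sets}
Let $d=0$. For small $\ep$, the limit shape $D_\ep$ is known to exist in spatially periodic media satisfying (t) \cite{JST}, in steady media \cite{RT,S}, and in case (t) with incompressible $b$ \cite{ZZ}.

\begin{cor}
Assume {\upshape(A)} and any of these three settings. Then
\[
\ol H_\ep(e)=1+\mu_0(e)\ep^{4/3}+o(\ep^{4/3})
\]
uniformly in $|e|=1$. The Hausdorff distance between $D_\ep$ and
\[
\{re:\ |e|=1,\ 0\le r\le1+\mu_0(e)\ep^{4/3}\}
\]
is $o(\ep^{4/3})$.
\end{cor}

\begin{proof}
The first claim is Theorem \ref{thm:main}. The radial function of $D_\ep$ in the direction $e$ is the minimum of $\ol H_\ep(e')/(e\cdot e')$ over unit vectors $e'$ with $e\cdot e'>0$. It is at most $\ol H_\ep(e)$, and at least $\ol H_\ep(e')$ for a minimizer $e'$. Since $\ol H_\ep\to1$ uniformly, $|e'-e|\to0$ uniformly. The second claim follows from the continuity of $\mu_0$.
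\end{proof}

\subsection*{Weak incompressible turbulence}
The proof of Theorem \ref{thm:main} allows the medium to depend on $\ep$, provided that (A) holds with a fixed $K$ and the covariances \eqref{Gamma} converge pointwise. Indeed, the limit of the media entered only through the convergence of covariances in Lemma \ref{lem:noise}.

Consider $a=0$ and $b(x,t)=v(x,\ep t)$, where $v$ satisfies (A) in case (x). The flow $\ep b$ then changes on the time scale of its own eddies. The limiting covariance is that of the frozen field $v(\cdot,0)$. Suppose that this field is isotropic, divergence free and not identically zero. Its spectral density has the form
\[
\phi(|k|)\big(\mathrm{Id}-k\otimes k/|k|^2\big),
\]
with $\phi\ge0$ not identically zero. Since $\Gamma$ has compact support,
\[
\sigma^2=\Gamma(0)=2\pi\int_{e^\perp}\phi(|k|)\,dk>0 .
\]
Thus \eqref{law} holds with a positive coefficient that does not depend on $e$. The same is true of the steady flow $v(x,0)$. For $d=0$, this is the law of Kerstein and Ashurst for weakly stirred fluids.

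\subsection*{Media that are stationary on a lattice}
The stationarity in \cite{JST}, like that of random checkerboards, is only with respect to integer translations. Replace (A1) by the invariance of the law under $\Z^{n+1}$, together with $\E a\equiv0$ and $\E b\equiv0$. Fix a direction $e$ whose coordinates, together with $1$, are rationally independent. Then \eqref{law} holds for this $e$, with
\[
\Gamma(y)=\int_{[0,1]^{n+1}}\int_\R\E\big[f(x+y+re,t+r)f(x,t)\big]\,dr\,dx\,dt .
\]

To see this, note that the moment bounds of Lemma \ref{lem:noise} do not use stationarity. The line $r\mapsto(re,r)$ is equidistributed on the torus, uniformly in its starting point. Hence $W_N$ converges in law to the same $W$ along every sequence of translates of the medium. Proposition \ref{prop:block} therefore holds for all translates at once. Steps 1--4 of Section \ref{sec:proofs} use only that proposition, Lemma \ref{lem:apriori} and (A3), and they apply without change.

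\end{document}
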